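\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}

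\title[Ax-Schanuel with arbitrary Galois group]{Ax-Schanuel for principal connections with arbitrary Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We remove the sparsity hypothesis from the Ax-Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo. For any Galois group, an atypical intersection with a horizontal leaf is explained either by a drop of the Galois group or by a coset in one commutative algebraic group attached to the connection. The resulting dimension formula is exact. The explaining subvariety is a component of a system of equations whose degree is linear in that of the given equations, and this is optimal.

We deduce that the original statement holds for complex variations of Hodge structure with quasi-unipotent local monodromy, and for many irregular connections. We also show that sparsity is necessary among reductive, nilpotent and non-affine groups, but not in general.
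\end{abstract}

\maketitle

\section{Introduction}

This paper concerns intersections of algebraic varieties with the leaves of a flat connection. Let $\pi:P\to Y$ be a principal bundle under a complex algebraic group $G$, over a smooth irreducible variety. Let $\nabla$ be a flat principal connection on it, with arbitrary singularities at infinity and with $\Gal(\nabla)=G$. Let $V\subset P$ be an irreducible algebraic subvariety, $\cL$ a horizontal leaf and $\cV\subset V\cap\cL$ an irreducible analytic subvariety. Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite[Theorem A]{BCFN} proved that if $G$ is \emph{sparse} and
\begin{equation}\label{atyp}
\dim V<\dim\cV+\dim G,
\end{equation}
then $\pi(\cV)$ lies in a $\nabla$-special subvariety. Our main theorem puts no condition on $G$. Its terms are defined just below.

\begin{thmx}\label{A}
Let $(\cA,a,\theta)$ be an Albanese datum of $\nabla$. Suppose that $\pi(\cV)$ lies in no $\nabla$-special subvariety. Let $\sigma+S$ be the smallest coset of an algebraic subgroup of $\cA$ that contains $a(\cV)$. Then
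\begin{equation}\label{main}
\dim V\ \geq\ \dim\cV+\dim[\fg,\fg]+\dim\theta(\Lie S).
\end{equation}
If $\cV$ is an irreducible component of $V\cap\cL$, then its Zariski closure is an irreducible component of $V\cap a^{-1}(\sigma+S)$, and has dimension exactly the right side of \eqref{main}.
\end{thmx}

Here $\fg=\Lie G$. An irreducible subvariety $X\subset Y$ is \emph{generic} if $\dim\Gal(\nabla|_X)=\dim G$, the group being computed over the smooth locus of $X$. The \emph{$\nabla$-special} subvarieties are the maximal non-generic ones. Asking the dimension of the group to drop gives a slightly stronger conclusion than in \cite{BCFN}. A Lie subalgebra of $\fg$ is \emph{dense} if it lies in the Lie algebra of no algebraic subgroup of smaller dimension than $G$. The group is \emph{sparse} if $\fg$ is its only dense subalgebra.

The connection form of $\nabla$, taken modulo $[\fg,\fg]$, is a closed $1$-form $\vartheta$ on $P$ with values in $\fa=\fg/[\fg,\fg]$. An \emph{Albanese datum} consists of a connected commutative algebraic group $\cA$, a morphism $a:P\to\cA$ and a linear map $\theta:\Lie\cA\to\fa$, viewed as an invariant form, with $a^*\theta=\vartheta$. One always exists (Proposition \ref{alb}). We fix it once, independently of $V$.

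Call an algebraic subgroup $S\subset\cA$ \emph{deficient} if $\theta(\Lie S)\neq\fa$. By Theorem \ref{A}, an intersection satisfying \eqref{atyp} lies over a $\nabla$-special subvariety or over a coset of a deficient subgroup. Conversely, if $V$ lies over such a coset, then every component of its intersection with a leaf satisfies \eqref{atyp} (Lemma \ref{converse}).

\begin{exam}\label{sqrt2}
Take $Y=G=\Gm^2$ and the equations $du_i/u_i=\sqrt2\,dy_i/y_i$ for $i=1,2$. The surface $V=\{u_1=y_2,\ u_2=y_1^2\}$ meets a leaf along the curve $y_2=y_1^{\sqrt2}$, whose projection is Zariski dense in $Y$. So the conclusion of \cite[Theorem A]{BCFN} fails. Here we may take $\cA=P=\Gm^4$. Then $S=V$ is deficient, and \eqref{main} reads $2\geq1+0+1$.
\end{exam}

Subgroups of sparse groups need not be sparse, so the theorem of \cite{BCFN} cannot always be applied again on a special subvariety. Theorem \ref{A} can. In particular it gives a bound for every intersection.

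\begin{corx}\label{B}
Let $X$ be the Zariski closure of $\pi(\cV)$, and let $H$ be the identity component of $\Gal(\nabla|_X)$. Then
$$\dim V\geq\dim\cV+\dim[H,H]+\varepsilon,$$
where $\varepsilon=0$ if $H=[H,H]$ and $\varepsilon=\max(1,\dim\Hom(H,\Ga))$ otherwise. Equality occurs for every connected reductive group $H$.
\end{corx}

Our second theorem bounds the complexity of the subvariety that explains an atypical intersection. It strengthens \cite[Theorem A]{BCFN} also when $G$ is sparse. Fix locally closed embeddings of $P$ and $Y$ in projective spaces.

\begin{thmx}\label{C}
There is a constant $C$, depending only on $\nabla$ and the embeddings, with the following property. Suppose that $V$ is cut out in $P$ by forms of degree at most $\delta$, and that \eqref{atyp} holds. Then there is an irreducible subvariety $Z$ with $\cV\subset Z\subset V$, whose closure is an irreducible component of the zero set of forms of degree at most $C\delta$, such that
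\begin{itemize}
\item[(i)] the Zariski closure $X$ of $\pi(Z)$ is non-generic, or
\item[(ii)] $a(Z)$ lies in a coset of a deficient subgroup.
\end{itemize}
If $G$ is sparse, then {\rm(i)} holds. In all cases
$$\deg Z,\ \deg X\ \leq\ C\deg(V)\,\delta^{\dim V-\dim Z}\ \leq\ C\deg(V)\,\delta^{\dim G-1}.$$
\end{thmx}

One may always take $\delta=\deg V$. So for sparse $G$ the projection of $\cV$ lies in a non-generic subvariety of degree at most $C(\deg V)^{\dim G}$. Example \ref{sharp} shows that the linear bound $C\delta$ is optimal up to the constant.

Say that $\nabla$ has the \emph{Ax-Schanuel property} if \eqref{atyp} always forces $\pi(\cV)$ into a $\nabla$-special subvariety. Say that $G$ has the property if every connection with Galois group $G$ has it. Many connections with non-sparse group have the property. The following are cases of the criterion in Theorem \ref{crit}.

\begin{thmx}\label{D}
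The Ax-Schanuel property holds for every external product of connections of the following two kinds:
\begin{itemize}
\item[(1)] regular singular connections underlying a polarizable complex variation of Hodge structure with quasi-unipotent local monodromy at infinity;
\item[(2)] semisimple linear connections on $\Gm$ that are regular singular at $0$ with rational exponents.
\end{itemize}
In case {\rm(1)} one has $\dim V\geq\dim\cV+\dim\Gal(\nabla|_X)$ for every $\cV$, with $X$ as in Corollary \ref{B}.
\end{thmx}

No integral structure is assumed in (1). Case (2) includes the exponential function and the irreducible confluent hypergeometric equations with rational parameters.

It is natural to guess that a group has the Ax-Schanuel property if and only if it is sparse. We prove this for several large classes and disprove it in general.

\begin{thmx}\label{E}
Let $G$ be connected.
\begin{itemize}
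\item[(a)] $G$ is sparse if and only if $G/[G,G]$ is a vector group or has dimension $1$.
\item[(b)] Suppose that the centre of $\fg$ is not contained in $[\fg,\fg]$, or that $G$ is reductive, nilpotent, non-affine, or of the form $H\times H$. Then $G$ has the Ax-Schanuel property if and only if it is sparse.
\item[(c)] The group
$$G_0=\left\{\begin{pmatrix}t&ts&b_1\\0&t&b_2\\0&0&1\end{pmatrix}:\ t\in\CC^*,\ s,b_1,b_2\in\CC\right\}$$
is not sparse, but has the Ax-Schanuel property. The same holds for every $G$ with a surjection onto $G_0$ that induces an isomorphism on $\fg/[\fg,\fg]$.
\end{itemize}
\end{thmx}

Proposition \ref{real} gives a necessary and sufficient condition for every connected group, in terms of algebraic Lie foliations. We do not know how to turn it into an explicit list of groups.

\subsection{Earlier work}

\subsubsection*{Work on non-sparse groups}
Bakker and Tsimerman \cite[\S3.1]{BT} showed that sparsity cannot simply be dropped, by an example on an abelian surface. They also proved the Ax-Schanuel property for admissible variations of integral mixed Hodge structure, whose monodromy is sparse. Kowalski \cite[Theorem 4.1]{Kow} announces a result with Gogolok, valid for all $G$: in flat coordinates, the Zariski closure of $\cV$ maps onto a piece of an analytic subgroup. That statement is essentially our Lemma \ref{gauss}. Both this lemma and Lemma \ref{galois} follow the proof in \cite[\S3.1]{BCFN}, and we claim no novelty for them. Theorem \ref{A} adds an algebraic description of the remaining intersections and their exact dimension.

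Trading a torus for a vector group, by passing from exponentials to logarithms, is explained in \cite{Kow} and used in \cite{BKKP}. Pila and Tsimerman \cite{PT} use generalized Jacobians to study abelian integrals through Ax's theorem \cite{Ax}. Our use of $\cA$ is in the same spirit.

\subsubsection*{Work on effectivity}
Binyamini and Daw \cite{BD} bound the degrees of the weakly optimal subvarieties of a subvariety of a Shimura variety by a polynomial in its degree. Pila and Scanlon \cite{PS} and Baldi and Urbanik \cite{BU} prove effective results for variations of Hodge structure. We know of no earlier linear bound as in Theorem \ref{C}. The chain of zero sets in its proof is modelled on zero estimates such as Philippon's \cite{Phi}.

\subsection{Organization of the paper}
Section 2 sets up the connection form and constructs $\cA$. Theorem \ref{A} and the inequality of Corollary \ref{B} are proved in Section 3, and Theorem \ref{C} in Section 4. Section 5 treats Theorem \ref{D}. Section 6 proves Theorem \ref{E} and the sharpness of Corollary \ref{B}.

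\section{The connection form and its abelian part}

\subsection{Conventions}
Varieties are complex and quasi-projective. We use the following facts from \cite[\S\S2.3--2.4]{BCFN}. The connection form $\Omega:TP\to\fg$ is regular, its kernel is the horizontal distribution, and it identifies each vertical tangent space with $\fg$. It satisfies
$$R_g^*\Omega=\Ad(g^{-1})\Omega,\qquad d\Omega+\tfrac12[\Omega,\Omega]=0.$$
Hence near any $p\in P$ there is a holomorphic map $\varphi$ to $G$ with $\varphi(p)=e$ and $\Omega=\varphi^{-1}d\varphi$. Its fibres are the local leaves. We call $\varphi$ a \emph{flat coordinate} at $p$.

The Zariski closure of a leaf is irreducible. It is a principal bundle under the Galois group, and on it $\Omega$ takes values in the Lie algebra of that group. This also applies to the restriction of $\nabla$ over the smooth locus of a subvariety. In particular $P$ is irreducible.

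Replacing $\cV$ by a small open subset of its smooth locus changes neither its dimension nor its Zariski closure. So we assume that $\cV$ is a connected complex submanifold of $P$ on which $\Omega$ vanishes, and we shrink it when convenient.

We need a classical lemma of Chevalley.

\begin{lem}\label{chev}
Every dense subalgebra $\fh\subset\fg$ contains $[\fg,\fg]$.
\end{lem}

\begin{proof}
Put $\mathfrak d=[\fh,\fh]$. For a subspace $\mathfrak m\supset\mathfrak d$, the $g\in G$ with $(\Ad(g)-1)\mathfrak m\subset\mathfrak d$ form an algebraic subgroup. Its Lie algebra is $\{x:[x,\mathfrak m]\subset\mathfrak d\}$. For $\mathfrak m=\fh$ this contains $\fh$, so density gives $[\fg,\fh]\subset\mathfrak d$. Therefore it also contains $\fh$ for $\mathfrak m=\fg$, and density gives $[\fg,\fg]\subset\mathfrak d$.
\end{proof}

\subsection{The Albanese datum}
The form $\vartheta$ is closed by the structure equation. The next statement is a known variant of the Albanese construction (compare \cite{FW}). We include a proof because we need a morphism defined on all of $P$.

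\begin{prop}\label{alb}
There are a connected commutative algebraic group $\cA$, a morphism $a:P\to\cA$ and a linear map $\theta:\Lie\cA\to\fa$ with $a^*\theta=\vartheta$.
\end{prop}

\begin{proof}
By taking products, it suffices to treat one closed scalar form $\vartheta$. The quasi-Albanese morphism $P\to B$ to a semi-abelian variety induces an isomorphism on $H^1(\cdot,\CC)$ \cite{Iit}. Let $0\to E\to B^\natural\to B\to0$ be the universal vector extension. The invariant forms on $B^\natural$ map isomorphically onto $H^1(B^\natural,\CC)=H^1(B,\CC)$ \cite[\S10.1]{De74}. Let $\varpi$ be the invariant form corresponding to the class of $\vartheta$.

On the $E$-torsor $P^\natural=P\times_BB^\natural$ the form $\vartheta-\varpi$ has class zero. By Grothendieck's comparison theorem it equals $dF$ for a regular function $F$. Restricting to the fibres gives $F(p+x)=F(p)-\ell(x)$ for $x\in E$, where $\ell$ is the linear form with $d\ell=\varpi|_E$.

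Embed $E$ in $B^\natural\times\Ga$ by $x\mapsto(x,-\ell(x))$, and let $\cA$ be the quotient. The map $P^\natural\to B^\natural\times\Ga$ with second coordinate $F$ is $E$-equivariant, so it descends to $a:P\to\cA$. The invariant form $\varpi+dz$ vanishes on $E$. It descends to a form $\theta$ on $\cA$, and $a^*\theta=\vartheta$.
\end{proof}

\begin{lem}\label{gen}
Let $W\subset P$ be smooth, irreducible and locally closed, and let $\sigma+S$ be the smallest coset containing $a(W)$. Then $\theta(\Lie S)$ is spanned by the spaces $\vartheta(T_pW)$, $p\in W$.
\end{lem}

\begin{proof}
For large $n$, the image of the morphism $W^{2n}\to\cA$ given by $\sum_{i=1}^n(a(p_i)-a(p_i'))$ is a connected algebraic subgroup. This subgroup is $S$. The morphism is generically submersive onto $S$. Hence $\Lie S$ is spanned by the spaces $da(T_pW)$, translated to the origin. Now apply $\theta$.
\end{proof}

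In particular the right side of \eqref{main} does not depend on the Albanese datum chosen.

\section{Subvarieties of constant type and Ax-Schanuel}

For an irreducible subvariety $Z\subset P$, let $Z^\circ$ be the set of smooth points $p$ at which $\Omega|_{T_pZ}$ has maximal rank. It is a dense Zariski open subset.

\begin{defn}
We say that $Z$ has \emph{type} $\fh$ if $\Omega(T_pZ)=\fh$ for all $p\in Z^\circ$.
\end{defn}

A type is a Lie subalgebra. Indeed $d\Omega$ is then $\fh$-valued on $Z^\circ$, and $[\Omega(v),\Omega(w)]=-d\Omega(v,w)$.

\begin{lem}\label{gauss}
Suppose that $\cV\subset Z$ and that $\cV$ meets $Z^\circ$. Then $\Omega(T_pZ)$ is independent of $p\in\cV\cap Z^\circ$, and has dimension at most $\dim Z-\dim\cV$. In particular, the Zariski closure of $\cV$ has a type.
\end{lem}

\begin{proof}
A flat coordinate $\varphi$ has constant rank on $Z^\circ$. So it maps a small open subset of $Z^\circ$ onto a submanifold $M\subset G$, and $\Omega(T_pZ)$ is the left translate to $e$ of $T_{\varphi(p)}M$. Now $\varphi$ is locally constant on $\cV$, and $\cV\cap Z^\circ$ is connected. This gives the independence. The bound holds because $T_p\cV\subset\ker\Omega$.

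If $\cV$ is Zariski dense in $Z$, then the morphism $p\mapsto\Omega(T_pZ)$ from $Z^\circ$ to a Grassmannian is constant on a Zariski dense set. Hence it is constant.
\end{proof}

\begin{lem}\label{galois}
Let $Z$ have type $\fh$, and let $X$ be the Zariski closure of $\pi(Z)$. If $H\subset G$ is a connected algebraic subgroup with $\fh\subset\Lie H$, then $\dim\Gal(\nabla|_X)\leq\dim H$.
\end{lem}

\begin{proof}
Let $Z'$ be the Zariski closure of $Z\cdot H$. The action map $Z^\circ\times H\to Z'$ is dominant. It pulls $\Omega$ back to $\Ad(h^{-1})\Omega+h^{-1}dh$, which has values in $\Lie H$. So $\Omega(T_pZ')\subset\Lie H$ on a dense smooth open subset of $Z'$. We may assume that this subset maps submersively to the smooth locus of $X$.

At such a point $p$, the space $T_pZ'$ contains the tangent space of the orbit $pH$. Hence it contains the vertical part, and so also the horizontal part, of each of its vectors. Thus $T_pZ'$ is the direct sum of $T_p(pH)$ and the horizontal lift of $T_{\pi(p)}X$. It follows that $\dim Z'=\dim X+\dim H$, and that $Z'$ contains an open piece of a leaf of $\nabla|_X$. The Zariski closure of this piece has dimension $\dim X+\dim\Gal(\nabla|_X)$.
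\end{proof}

For an algebraic subgroup $S\subset\cA$, let $\fh_S\subset\fg$ be the inverse image of $\theta(\Lie S)$. It is an ideal of dimension $\dim[\fg,\fg]+\dim\theta(\Lie S)$.

\begin{prop}\label{type}
Let $Z$ have type $\fh$, and suppose that the Zariski closure of $\pi(Z)$ is generic. Then $\fh$ is dense, and $\fh=\fh_S$, where $\sigma+S$ is the smallest coset containing $a(Z)$.
\end{prop}

\begin{proof}
Lemma \ref{galois} shows that $\fh$ is dense. By Lemma \ref{chev} it contains $[\fg,\fg]$. By Lemma \ref{gen}, applied to $Z^\circ$, its image in $\fa$ is $\theta(\Lie S)$.
\end{proof}

\begin{lem}\label{converse}
Let $V'\subset P$ be irreducible, with $a(V')$ contained in a coset of an algebraic subgroup $S$. For every $p\in V'$, the intersection of $V'$ with the local leaf through $p$ has dimension at least $\dim V'-\dim\fh_S$ at $p$.
\end{lem}

\begin{proof}
Let $\varphi$ be a flat coordinate at $p$. Let $x$ be the local homomorphism from $G$ to the vector group $\fg/\fh_S$ whose differential is the projection. Then $d(x\circ\varphi)$ is $\Omega$ modulo $\fh_S$, which vanishes on the smooth locus of $V'$. So $x\circ\varphi=0$ on $V'$ near $p$. Complete $x$ to local coordinates on $G$ at $e$. Then $V'\cap\varphi^{-1}(e)$ is defined in $V'$ by the remaining $\dim\fh_S$ coordinates.
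\end{proof}

\subsection{Proof of Theorem \ref{A}}
Let $Z\subset V$ be the Zariski closure of $\cV$. By Lemma \ref{gauss} it has a type $\fh$ with $\dim\fh\leq\dim Z-\dim\cV$. By hypothesis the Zariski closure of $\pi(Z)$ is generic. A coset contains $a(\cV)$ if and only if it contains $a(Z)$. So Proposition \ref{type} gives $\fh=\fh_S$, which proves \eqref{main}.

Now let $\cV$ be a component of $V\cap\cL$, and choose $p\in\cV$ on no other component. Let $V'$ be an irreducible component of $V\cap a^{-1}(\sigma+S)$ containing $Z$. Near $p$, the intersection of $V'$ with the local leaf is $\cV$. Lemma \ref{converse} gives
$$\dim V'\leq\dim\cV+\dim\fh_S\leq\dim Z.$$
Hence $V'=Z$ and both inequalities are equalities.\qed

\subsection{Proof of the inequality in Corollary \ref{B}}
Shrink $\cV$ so that it lies over the smooth locus of $X$. Replace $Y$ by that locus, and $P$ by the Zariski closure of the leaf of $\nabla|_X$ containing $\cV$. The projection of $\cV$ is now Zariski dense, so the proof above applies. It gives a dense subalgebra $\fh\subset\Lie H$ with $\dim\fh\leq\dim V-\dim\cV$.

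This subalgebra contains $\Lie[H,H]$. Its image in the Lie algebra of any quotient of $H$ is dense. So its image in $\Lie(H/[H,H])$ is non-zero unless $H=[H,H]$. It also maps onto the Lie algebra of the largest vector quotient of $H$, because every subspace there is algebraic. Thus $\dim\fh\geq\dim[H,H]+\varepsilon$.\qed

\section{Degree bounds}

The Zariski closure of $\cV$ is not given by equations that we control. We will replace it by a possibly larger subvariety that has a type. The main point is to compute tangent spaces from equations whose degree grows only by a constant factor.

\subsection{Transversal equations}
The next lemma is an application of multiplier ideals of a standard kind. See \cite{CP} for related interpolation bounds. We use Nadel's vanishing theorem in the following form \cite[Corollary 9.4.15]{Laz}. If $\mathfrak b$ is a non-zero ideal sheaf on $\PP^N$ generated by forms of degree $d$, and $\tau>0$ is rational, then
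\begin{equation}\label{nadel}
H^i\big(\PP^N,\mathcal J(\mathfrak b^\tau)(m)\big)=0\qquad\text{for } i>0\text{ and } m+N+1>\tau d.
\end{equation}

\begin{lem}\label{trans}
Let $\overline Z\subset\PP^N$ be an irreducible component, of codimension $n\geq1$, of the zero set of some forms of degree $d$. Then there are $n$ forms of degree $nd$ that generate the ideal of $\overline Z$ at its generic point.
\end{lem}

\begin{proof}
Let $\mathfrak b$ be the ideal sheaf generated by the given forms. Take a log resolution $\mu$ of $\mathfrak b$ that dominates the blow-up of $\overline Z$. Write $\sum r_iE_i$ for the divisor of $\mathfrak b$ and $\sum k_iE_i$ for the relative canonical divisor. Then
$$\mathcal J(\mathfrak b^\tau)=\mu_*\mathcal O\Big(\sum(k_i-\lfloor\tau r_i\rfloor)E_i\Big).$$
Consider the $E_i$ with $r_i>0$ and $\mu(E_i)\supset\overline Z$. Since $\overline Z$ is a component of the zero set, they all satisfy $\mu(E_i)=\overline Z$. Let $\tau$ be the minimum of $(k_i+1)/r_i$ over these divisors. The exceptional divisor of the blow-up has $k_i=n-1$ and $r_i\geq1$, so $\tau\leq n$.

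For these divisors $k_i-\lfloor\tau r_i\rfloor\geq-1$, with equality at least once. For the other divisors whose image contains $\overline Z$, the coefficient is $k_i\geq0$. Hence $\mathcal J=\mathcal J(\mathfrak b^\tau)$ equals the ideal of $\overline Z$ at its generic point.

By \eqref{nadel}, $H^i(\mathcal J(nd-i))=0$ for $1\leq i\leq N$. By Mumford's regularity theorem \cite[Theorem 1.8.3]{Laz}, $\mathcal J(nd)$ is globally generated. Among its sections, choose $n$ that form a regular system of parameters at the generic point of $\overline Z$.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
Let $P\subset\PP^N$, with closure $\overline P$. Cover $P$ by finitely many affine open sets $P_\nu=\overline P\cap\{h_\nu\neq0\}$, each inside a standard chart $\mathbb A^N$. Choose them so that on each $P_\nu$ the map $\pi$ is given by forms without common zero. On $P_\nu$, the product of $\Omega$ with a power of $h_\nu$ is the restriction of a $\fg$-valued polynomial $1$-form $\widetilde\Omega$ on $\mathbb A^N$.

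Let $c\geq1$ bound the degrees of the coefficients of these $1$-forms, of the forms giving $\pi$, and of a set of equations for $\overline P$. Put $C_0=N^2+Nc+1$. We may assume that $\cV$ lies in one $P_\nu$.

\begin{lem}\label{step}
Let $\overline Z\subset\overline P$ be an irreducible component of the zero set of some forms of degree $d$, and suppose that $Z=\overline Z\cap P$ contains $\cV$. Suppose that every form of degree $C_0d$ vanishing on $\cV$ vanishes on $Z$. Then $\cV$ meets $Z^\circ$, and $Z$ has a type.
\end{lem}

\begin{proof}
Work in the chart, with coordinates $x_1,\dots,x_N$. Let $f_1,\dots,f_n$ be the polynomials given by Lemma \ref{trans}, with no polynomials if $\overline Z=\PP^N$. Let $r$ be the rank of $\Omega$ on $Z^\circ$. Choose a basis of $\fg$, and let $\widetilde\Omega_I$ be the wedge product of the components of $\widetilde\Omega$ indexed by a set $I$ of size $r$. Write
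$$\widetilde\Omega_I\wedge df_1\wedge\dots\wedge df_n=\sum_J q_{I,J}\,dx_J.$$
The polynomials $q_{I,J}$ have degree at most $rc+n^2d\leq C_0d$.

Some $q_{I_0,J}$ does not vanish identically on $Z$. Let $p\in Z\cap P_\nu$ be any point where it is non-zero. The $df_i$ are independent at $p$, so $Z$ is smooth there and $T_pZ=\bigcap\ker df_i$. The rank of $\Omega$ on $T_pZ$ is $r$, so $p\in Z^\circ$. Moreover $(q_{I,J}(p))_I$ is a Pl\"ucker vector of the subspace $\Omega(T_pZ)$.

By hypothesis $q_{I_0,J}$ does not vanish identically on $\cV$. Choose $p$ as above in $\cV$. By Lemma \ref{gauss}, the polynomials
$$q_{I_0,J}(p)\,q_{I,J}-q_{I,J}(p)\,q_{I_0,J}$$
vanish on $\cV$. By hypothesis they vanish on $Z$. So $\Omega(T_{p'}Z)=\Omega(T_pZ)$ for $p'$ in a dense open subset of $Z^\circ$, and hence for all $p'\in Z^\circ$.
\end{proof}

For $0\leq i\leq N+1$ put $d_i=c\,C_0^i\delta$. Let $T_i\subset\PP^N$ be the common zero set of all forms of degree $d_i$ that vanish on $\cV$. The $T_i$ decrease with $i$, and we have $T_0\subset\overline P$ and $T_0\cap P\subset V$. Let $m_i$ be the largest dimension of a component of $T_i$ containing $\cV$. Then $N\geq m_0\geq\dots\geq m_{N+1}\geq0$, so $m_i=m_{i+1}$ for some $i\leq N$.

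Let $\overline Z$ be a component of $T_{i+1}$ of this dimension that contains $\cV$. It is also a component of $T_i$. Lemma \ref{step} therefore applies with $d=d_i\leq c\,C_0^N\delta$. So $Z=\overline Z\cap P\subset V$ has a type $\fh$, and Lemma \ref{gauss} gives
$$\dim\fh\leq\dim Z-\dim\cV\leq\dim V-\dim\cV<\dim G.$$
If $X$ is generic, Proposition \ref{type} shows that $\fh=\fh_S$ is a proper dense subalgebra. Then $G$ is not sparse and $S$ is deficient. This proves the alternative.

For the degrees, start with the closure of $V$. As long as the current variety strictly contains $\overline Z$, it does not lie in $T_i$. Cut it by a form of degree $d_i$ that vanishes on $T_i$ but not on it, and keep a component containing $\overline Z$. B\'ezout's inequality gives
$$\deg Z\leq\deg(V)\,d_i^{\,\dim V-\dim Z}.$$
Next cut $Z$ by $\dim Z-\dim X$ general hyperplanes, and pull back $\dim X$ general hyperplanes under $\pi$. B\'ezout's inequality now gives $\deg X\leq c^N\deg Z$. Finally $\dim V-\dim Z\leq\dim V-\dim\cV\leq\dim G-1$. Enlarging $C$ completes the proof.\qed

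\begin{exam}\label{sharp}
Let $n\geq2$, $Y=\Gm^n$ and $G=\Ga^2$, with equations $dv_1=dy_1/y_1$ and $dv_2=dy_n/y_n$. Put
$$V=\{y_{i+1}=y_i^\delta\ \text{ for } i<n,\quad v_2=\delta^{n-1}v_1\}.$$
This surface has degree $\delta^{n-1}$ and meets a leaf along a Zariski dense curve $\cV$. So \eqref{atyp} holds, and necessarily $Z=V$. Distinct monomials in $y$ of degree less than $\delta$ restrict to distinct powers of $y_1$. Hence every polynomial of degree less than $\delta$ vanishing on $V$ is a multiple of $v_2-\delta^{n-1}v_1$. Thus $Z$ is not a component of a system of degree less than $\delta$.

A subvariety on which $y_1$ and $y_n$ are algebraically independent is generic, since no non-trivial combination of $dy_1/y_1$ and $dy_n/y_n$ is exact on it. So every non-generic subvariety containing $\pi(\cV)$ dominates the plane curve $y_n=y_1^{\delta^{n-1}}$, and has degree at least $\deg V$. The first bound for $\deg X$ in Theorem \ref{C} is therefore attained here, up to the constant. We do not claim that the exponent $\dim G-1$ is optimal.
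\end{exam}

\section{Application to Hodge structures and irregular connections}

The residues of a closed regular $1$-form on a smooth variety are taken along the boundary components of a smooth compactification with normal crossings. Call such a form \emph{unitary} if it has logarithmic poles, rational residues and purely imaginary periods.

Under a morphism of smooth varieties, a small loop around a boundary divisor maps to an integral combination of such loops in homology. So unitary forms pull back to unitary forms, and forms without residues pull back to forms without residues. A unitary form without residues is zero: it is holomorphic on a projective manifold and has purely imaginary periods.

Let $G^\circ$ be the identity component of $G$. For a homomorphism $\chi$ from $G^\circ$ to $\Gm$ or $\Ga$, put $\vartheta_\chi=d\chi\circ\Omega$. This is a closed regular form on $P$.

\begin{thm}\label{crit}
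Suppose that $G$ is affine and that
\begin{itemize}
\item[(i)] for each $\chi:G^\circ\to\Gm$, the form $\vartheta_\chi$ is the sum of an exact form and a unitary form;
\item[(ii)] for each $\psi:G^\circ\to\Ga$, the form $\vartheta_\psi$ has no residues.
\end{itemize}
Then $\nabla$ has the Ax-Schanuel property.
\end{thm}

\begin{proof}
Suppose not. By Section 3, the Zariski closure $Z$ of some $\cV$ has a proper dense type $\fh\supset[\fg,\fg]$. Choose a non-zero linear form $\lambda$ on $\fg$ that vanishes on $\fh$. The group $G^\circ/[G^\circ,G^\circ]$ is the product of a torus and a vector group. So we can write
$$\lambda=\lambda_1d\chi_1+\dots+\lambda_sd\chi_s+d\psi,$$
where the $\chi_i$ are non-trivial multiplicative characters, $\psi$ is additive, and the $\lambda_i\in\CC$ are linearly independent over $\QQ$. We have $s\geq1$, since otherwise $\fh\subset\Lie\ker\psi$, contrary to density.

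On $Z^\circ$ we have $\sum\lambda_i\vartheta_{\chi_i}+\vartheta_\psi=0$. Take residues along the boundary of $Z^\circ$. Those of $\vartheta_\psi$ vanish and those of the $\vartheta_{\chi_i}$ are rational. By the independence of the $\lambda_i$, the form $\vartheta_{\chi_1}$ has no residues on $Z^\circ$. Its unitary part therefore vanishes there, so $\vartheta_{\chi_1}=df$ on $Z^\circ$ for a regular function $f$.

Since $\cV$ is horizontal, $f$ is constant on $\cV$, and hence on $Z$. Thus $\fh\subset\Lie\ker\chi_1$, again contrary to density.
\end{proof}

\subsection{Proof of Theorem \ref{D}}
The Galois group of an external product is the product of the Galois groups. So conditions (i) and (ii) pass to external products. In both cases (1) and (2) the group $G^\circ$ is reductive, so (ii) is empty. A character $\chi$ of $G^\circ$ defines a rank one connection on the finite \'etale cover $Y'=P/G^\circ$. It is a direct summand of a tensor construction on the pull-back of $\nabla$.

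In case (1) we use Deligne's theorem \cite[1.12--1.13]{De87}: the local system of a polarizable complex variation is semisimple, and its simple summands underlie polarizable complex variations. A rank one summand is therefore unitary. It is regular singular and has finite local monodromy. In a local trivialization of its logarithmic extension, $\vartheta_\chi$ is $du/u$ plus a logarithmic form with rational residues. The exponentials of its periods are monodromy values, so they have modulus $1$. Hence $\vartheta_\chi$ is unitary.

The hypotheses of (1) are preserved by restriction to the smooth locus of $X$. Applying the Ax-Schanuel property there, as in the proof of Corollary \ref{B}, gives the last assertion of the theorem.

In case (2), $Y'$ is again $\Gm$, with coordinate $z$. The rank one connection is regular singular at $0$ with a rational exponent. Hence $\vartheta_\chi=du/u-r\,dz/z-df$, with $r\in\QQ$ and $f\in\CC[z]$. So (i) holds.\qed

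\begin{rem}
The conditions in Theorem \ref{crit} cannot be omitted. Example \ref{sqrt2} is a unitary local system whose residues are irrational. The example of \cite[\S3.1]{BT} has rational residues, but its periods are not imaginary. For (ii), take $du/u=dx$ and $dv=dy/y$ over $\mathbb A^1\times\Gm$. The surface $\{u=y,\ v=x\}$ meets a leaf along the curve $y=e^x$, whose projection is Zariski dense.
\end{rem}

\section{Groups with the Ax-Schanuel property}

In this section $G$ is connected.

\subsection{Realizable Lie algebras}

\begin{defn}
A Lie algebra $\fh$ is \emph{realizable} if some smooth irreducible variety $W$ carries a regular $\fh$-valued $1$-form $\alpha$ such that $\alpha$ is surjective at every point, $d\alpha+\frac12[\alpha,\alpha]=0$, and some leaf of $\ker\alpha$ is Zariski dense.
\end{defn}

A quotient of a realizable algebra is realizable, since passing to it only enlarges the leaves.

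\begin{prop}\label{real}
The group $G$ has the Ax-Schanuel property if and only if no proper dense subalgebra of $\fg$ is realizable. More precisely, for each realizable dense $\fh$ there are a connection with Galois group $G$ and an intersection with Zariski dense projection such that $\dim V-\dim\cV=\dim\fh$.
\end{prop}

\begin{proof}
If the property fails for $\cV$, then its Zariski closure $Z$ has a proper dense type. This type is realized by $\Omega$ on $Z^\circ$.

Conversely, let $(W,\alpha)$ realize a dense $\fh$. On $W\times G\to W$ take the flat connection with form $g^{-1}dg+\Ad(g^{-1})\alpha$. Put $V=W\times\{e\}$, and let $\cV\subset V$ be a piece of a Zariski dense leaf of $\ker\alpha$. Then $\dim V-\dim\cV=\dim\fh$. The Zariski closure of the horizontal leaf containing $\cV$ contains $V$. So the Lie algebra of the Galois group contains $\fh$, and the Galois group is $G$.
\end{proof}

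The next lemma uses the classical approach to the inverse problem through monodromy \cite{TT}.

\begin{lem}\label{inverse}
There is a connection with Galois group $G$ on the trivial bundle over an open subset of $\mathbb A^1$. In particular $\fg$ is realizable. Given a non-trivial character $\chi:G\to\Gm$, one can arrange that
$$\vartheta_\chi=\frac{du}u-\frac{\sqrt2}n\,\frac{dy}y,\qquad u=\chi(g),$$
for some integer $n\geq1$.
\end{lem}

\begin{proof}
Consider the equation $dg\,g^{-1}=\sum_{j=0}^m\xi_j\,dy/(y-j)$ with $\xi_j\in\fg$. The map sending $(\xi_j)$ to the tuple $(M_j)\in G^{m+1}$ of monodromies around the poles is holomorphic. Its differential at $0$ is multiplication by $2\pi i$. So every tuple near the identity arises from small $\xi_j$.

Take a basis $(e_k)$ of $\fg$ and a large $n$. Let the $M_j$ be the elements $\exp(2\pi ie_k/n)$ and $\exp(2\pi i\sqrt2\,e_k/n)$. The closed subgroup they generate contains the groups $\exp(i\mathbb Re_k)$, so it is Zariski dense. The Galois group contains the monodromy, so it is $G$.

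Given $\chi$, choose the basis with $d\chi(e_0)=\sqrt2$ and $d\chi(e_k)=0$ for $k\geq1$. For $e_0$ use only the element $M_0=\exp(2\pi ie_0/n)$. The monodromy is still Zariski dense: its closure contains $(\ker\chi)^\circ$, and $\chi(M_0)$ has infinite order. We have $\chi(M_j)=\exp(2\pi i\,d\chi(\xi_j))$, and the $\xi_j$ are small. Hence $d\chi(\xi_0)=\sqrt2/n$ and $d\chi(\xi_j)=0$ for $j\geq1$.
\end{proof}

It follows that a dense subalgebra $\fh$ is realizable whenever $\fg$ is the sum of $\fh$ and the centre of $\fg$. Indeed $\fh$ then has a central complement, so it is a quotient of $\fg$.

If $G$ is reductive and not semisimple, apply this to the sum of $[\fg,\fg]$ and a line that is dense in the centre. Proposition \ref{real} then gives equality in Corollary \ref{B}. If $G$ is semisimple, equality holds for $V=P$.

\subsection{Proof of Theorem \ref{E}(a) and (b)}
Put $A=G/[G,G]$. By Lemma \ref{chev}, the dense subalgebras of $\fg$ are the inverse images of the dense subspaces of $\fa=\Lie A$. If $A$ is a vector group or $\dim A=1$, every subspace is algebraic, and $G$ is sparse.

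Suppose that neither holds. Let $\lambda\in\fa^*$ be non-zero with algebraic kernel. The corresponding quotient of $A$ is $\Ga$, $\Gm$ or an elliptic curve. In the first case $\lambda$ lies in the proper subspace $\Hom(A,\Ga)$ of $\fa^*$. In the other cases it lies on one of countably many lines, because a semi-abelian variety has countably many connected algebraic subgroups. As $\dim A\geq2$, a very general $\lambda$ avoids all these subspaces. Its kernel is a non-algebraic hyperplane, and so is dense. This proves (a).

Sparse groups have the Ax-Schanuel property, by Proposition \ref{real}. Suppose that $G$ is not sparse and that $z\in\fg$ is central and not in $[\fg,\fg]$. Choose the very general $\lambda$ above with $\lambda(z)\neq0$. Its kernel $\fh\subset\fg$ is proper and dense, and $\fg=\fh\oplus\CC z$. So $\fh$ is realizable and the property fails.

Such a $z$ exists if $G$ is reductive and not semisimple, or affine nilpotent and not unipotent, since $G$ then has a central torus not contained in $[G,G]$. Semisimple and unipotent groups are sparse by (a). Such a $z$ also exists if $G$ is not affine. Indeed $G$ is then the product of its centre and its largest connected affine subgroup \cite{Ros}, and the latter contains $[G,G]$.

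There remains $G=H\times H$ with $H$ affine. If $H$ has no non-trivial character, then $G$ is sparse. Otherwise take the external square of the connection for $H$ given by Lemma \ref{inverse}. On a suitable local leaf we have $u_i=y_i^{\sqrt2/n}$ for $i=1,2$. Let $\cV$ be the curve in this leaf over $y_2=y_1^{\sqrt2}$. It lies in
$$\{u_1^n=y_2,\ u_2^n=y_1^2\},$$
which has pure dimension $\dim G$. So \eqref{atyp} holds for a component $V$ of this set, while $\pi(\cV)$ is Zariski dense. The property fails, and (b) is proved.\qed

\subsection{Proof of Theorem \ref{E}(c)}
We have $G_0/[G_0,G_0]=\Gm\times\Ga$. So the groups in question are not sparse, by (a). The proper dense subalgebras of $\Lie G_0$ are
$$\fh_c=\left\{\begin{pmatrix}x&cx&b_1\\0&x&b_2\\0&0&0\end{pmatrix}\right\},\qquad c\in\CC^*.$$
For $G$ as in the statement, each proper dense subalgebra of $\fg$ maps onto some $\fh_c$. By Proposition \ref{real}, it suffices to prove the following.

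\begin{prop}
For $c\neq0$, the Lie algebra $\fh_c$ is not realizable.
\end{prop}

We use a theorem of Loray, Pereira and Touzet \cite[Theorem E]{LPT}. It states that a flat meromorphic $\mathfrak{sl}_2$-connection on a projective manifold satisfies one of the following, up to projective birational equivalence:
\begin{itemize}
\item[(1)] after a generically finite base change, its matrix is diagonal or strictly upper triangular;
\item[(2)] it is the pull-back of a connection on a curve by a rational map;
\item[(3)] its monodromy is Zariski dense.
\end{itemize}

\begin{proof}
Suppose that $(W,\alpha)$ realizes $\fh_c$, and let $K$ be an algebraic closure of $\CC(W)$. The components $\omega,\eta_1,\eta_2$ of $\alpha$ are linearly independent over $K$ and satisfy
$$d\omega=0,\qquad d\eta_2+\omega\wedge\eta_2=0,\qquad d\eta_1+\omega\wedge\eta_1=-c\,\omega\wedge\eta_2.$$

\emph{Step 1: there are no algebraic first integrals.} Let $f\in K$, with $df$ in the $K$-span of $\omega,\eta_1,\eta_2$. On a generically finite cover of $W$, the function $f$ is constant on a lifted piece of the dense leaf. That piece is Zariski dense, so $f\in\CC$. By the independence of the three forms it follows that, for all $u\in K^*$ and $v\in K$,
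\begin{equation}\label{nonexact}
\omega\neq du/u,\qquad \eta_2\neq dv+v\omega.
\end{equation}

\emph{Step 2: descent to a curve.} On a smooth projective model of $W$, consider the flat connection with matrix
$$\begin{pmatrix}\omega/2&\eta_2\\0&-\omega/2\end{pmatrix}.$$
Its monodromy is triangular, which excludes (3). Over $K$, a projective equivalence of $\mathfrak{sl}_2$-connections lifts to a gauge equivalence, since square roots exist. By \eqref{nonexact}, the connection has exactly one invariant line over $K$, and that line has no non-zero horizontal section. This excludes (1).

So there is an algebraically closed subfield $k\subset K$ of transcendence degree $1$, and a basis in which the matrix has entries in $\Omega^1_k$. The slope of the invariant line in this basis satisfies a Riccati equation with coefficients in $\Omega^1_k$. Its differential thus lies in $K\cdot\Omega^1_k$, so the slope is algebraic over $k$ and the line is defined over $k$.

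We may therefore take the new matrix to be upper triangular, with diagonal entries $\pm\omega_0/2$ and corner entry $\eta_0$. The change of basis is then triangular too. It gives $u\in K^*$ and $v\in K$ with
$$\omega=\omega_0+\frac{du}u,\qquad u\eta_2=\eta_0+Dv,\qquad\omega_0,\eta_0\in\Omega^1_k,$$
where $D=d+\omega_0\wedge$. If $u\in k$, then $\omega$ is proportional to $dx$ for a non-constant $x\in k$, contrary to Step 1. So $u$ is transcendental over $k$.

\emph{Step 3: a residue.} Put $\xi=u\eta_1-cv\omega$. We have
$$D(u\eta_1)=-c\,\omega\wedge(\eta_0+Dv),\qquad D(v\omega)=-\omega\wedge Dv,\qquad\omega_0\wedge\eta_0=0.$$
Therefore
\begin{equation}\label{res}
D\xi=-c\,\frac{du}u\wedge\eta_0.
\end{equation}
Extend $u$ to a transcendence basis $u,y_1,\dots,y_s$ of $K/k$. Let $\kappa\subset K$ be the algebraic closure of $k(y_1,\dots,y_s)$. Embed $K$ in the field of Puiseux series in $u$ over $\kappa$. Write $\xi=h\,du/u+\xi'$ with $\xi'\in K\otimes_\kappa\Omega^1_\kappa$, and let $h_0\in\kappa$ be the constant term of $h$. The part of $D\xi$ involving $du$ is
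$$\frac{du}u\wedge\big(u\,\partial_u\xi'-d_\kappa h-h\omega_0\big),$$
where $d_\kappa$ acts on the coefficients of the series. The series $u\,\partial_u\xi'$ has no constant term. Comparing constant terms in \eqref{res} gives $Dh_0=c\eta_0$. Hence $u\eta_2=D(v+h_0/c)$. With $w=(v+h_0/c)/u$ this says that $\eta_2=dw+w\omega$, contrary to \eqref{nonexact}.
\end{proof}

\end{document}
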